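# Instantaneously complete Ricci flows in higher dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the interior of every compact Riemannian manifold with boundary, of dimension $n\ge3$, can be evolved by a Ricci flow that is complete for all $t>0$. The same holds for the complement of any codimension-two submanifold of a closed manifold. No symmetry, curvature sign or complex structure is assumed. In contrast with surfaces, a boundary always produces an infinite-dimensional family of such flows. In dimension three, among flows with bounded curvature at positive times, the complement of a submanifold can be flowed in this way exactly when the submanifold has no isolated points. From the Euclidean ball we obtain an immortal flow that converges, after rescaling, to hyperbolic space.

## 1. Introduction

A Ricci flow $\partial_tg=-2\operatorname{Ric}$, smooth on $M\times[0,T]$, is *instantaneously complete* if $g(t)$ is complete for every $t>0$. Giesen and Topping [GT] proved that every Riemannian surface is the initial value of such a flow, and that $g(t)/2t$ converges to the complete conformal hyperbolic metric when there is one. Topping [T1] proved that the flow is unique.

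In [T2, §4] Topping raises the question of how much of this theory survives in higher dimensions. Existence cannot be expected for arbitrary data. To my knowledge, the question was open even for the three-dimensional analogues of his two basic examples, the flat disc and the punctured plane. The best previous results are the following.

* Instantaneously complete Kähler–Ricci and Chern–Ricci flows exist under complex-geometric hypotheses, for example on strictly pseudoconvex domains (Ge–Lin–Shen [GLS], Huang–Lee–Tam [HLT]). Huang and Peng [HP1] proved uniqueness for a fixed complex structure, including on the ball. Rotating the complex structure gives a finite-dimensional family of Ricci flows from a Euclidean ball of even dimension at least four.
* For the Yamabe flow on the complement of a submanifold $S$ of a closed $n$-manifold, Schulz [Sc] proved existence exactly when $\dim S>(n-2)/2$.
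* From *complete* initial metrics, Ricci flow is unique if $|\mathrm{Rm}|\le C/t$ (Lee [Le]). It is unique without curvature assumptions on the flow if the initial Ricci curvature is bounded below and the injectivity radius is uniformly positive (Huang–Peng [HP2]).
* G. Li [L1, L2] flowed geodesic balls of hyperbolic space with prescribed boundary mean curvature. His flows are incomplete at every finite time and become complete as $t\to\infty$.

The existence results in the first two items rest on a scalar equation, which is not available for the Riemannian Ricci flow.

### Results

Let $(N^n,g_0)$ be a closed Riemannian manifold, $S$ a closed embedded submanifold, and $M=N\setminus S$. Let $r$ be the distance to $S$ and $Y$ the unit normal bundle. Identify a punctured tube around $S$ with $(0,3r_0]\times Y$, and put $m=n-1$.

The part $Y_1$ of $Y$ over the codimension-one components is a double cover of them, and we give it the induced metric. A smooth field $A$ of symmetric endomorphisms of $TY_1$ is *admissible* if at every point
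$$\operatorname{tr}A^2=1,\qquad 0<\lambda_{\max}(A)<2\lambda_{\min}(A).$$
For example, $A=I/\sqrt m$ is admissible.

**Theorem A.** *Let $n\ge3$, and suppose every component of $S$ has codimension one or two. For each admissible $A$ there is an instantaneously complete Ricci flow $g(t)$ on $M\times[0,T]$, for some $T>0$, with $g(0)=g_0$ and $|\mathrm{Rm}|\le C/t$. For $y\in Y_1$ its scalar curvature satisfies*
$$t\,R_{g(t)}(r,y)\longrightarrow-\tfrac12\big(1+(\operatorname{tr}A(y))^2\big)\qquad\text{as }t\to0\text{ and }r^2/t\to0.\tag{1}$$

**Corollary.** *The interior of any compact Riemannian manifold of dimension $n\geq3$ with nonempty boundary is the initial value of an infinite-dimensional family of instantaneously complete Ricci flows with $|\mathrm{Rm}|\le C/t$. No two of them agree on any interval $[0,\delta]$.*

**Theorem B.** *Let $S$ be a closed subset of a Riemannian three-manifold $(N,g_0)$, and suppose $S$ has an isolated point. Then no instantaneously complete Ricci flow starting from $(N\setminus S,g_0)$ has bounded curvature on every interval $[\delta,T]$, $\delta>0$.*

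Theorems A and B give the three-dimensional criterion in the abstract. In particular every knot complement can be flowed, while a punctured three-manifold cannot be flowed in this class.

**Theorem C.** *Let $n\ge 3$ and let $g_0=d\rho^2+\varphi(\rho)^2g_{S^m}$ be a smooth metric on a closed $n$-ball with $\varphi'\ge1$, such as a Euclidean or hyperbolic ball. The flow on its interior with $A=I/\sqrt m$ extends to all $t>0$. As $t\to\infty$, $g(t)/(2mt)$ converges smoothly to a complete hyperbolic metric $g_\infty$, and $\sup|g(t)/(2mt)-g_\infty|_{g_\infty}=O(1/t)$.*

I do not settle codimension at least three when $n\ge4$, or whether the curvature hypothesis in Theorem B can be removed.

### Method

The idea taken from Li [L2] is to send the boundary to infinity by creating a negatively curved region next to it. He controls this region by ordering the radial and tangential sectional curvatures, $K\le L<0$, and comparing them with a homothetic hyperbolic solution.

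We compress this region into a self-similar layer of width $\sqrt t$, so that the process takes no time. For $A=I/\sqrt m$ the layer satisfies Li's ordering. Its possible linear instability is bounded by a multiple of the gap $L-K$, and this bound is strictly below the rate $t^{1/2}$ at which the boundary geometry enters. This allows us to remove all symmetry by the standard gluing strategy of building a high-order approximate solution and correcting it. Theorem C uses Li's comparison directly.

Throughout, $C$ may change from line to line, and $T$ is decreased finitely many times.

## 2. The two models

Write $t=\varepsilon^2$. For metrics $\gamma$ and vector fields $X$ depending on $\varepsilon$, put
$$\mathcal E(\gamma,X)=\tfrac12\varepsilon\partial_\varepsilon\gamma+\gamma+2\operatorname{Ric}(\gamma)-\mathcal L_X\gamma .$$
The equation $\mathcal E=0$ says that $g=t\gamma$ solves $\partial_tg=-2\operatorname{Ric}+\mathcal L_{X/t}g$.

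A function is *rapidly decreasing* if it and all its derivatives are $O(s^{-l})$ as $s\to+\infty$, for every $l$. Both models are asymptotically flat as $s\to+\infty$ and have a complete end at $s=-\infty$. Both have $X=\beta\partial_s$, where $\beta>0$ and $\beta-s/2$ is rapidly decreasing.

### Codimension one

Let $q(s)\in(0,1)$ solve
$$q'=-2bq,\qquad b=\sqrt{(q-1-\log q)/2},$$
and put $p=\sqrt{q/2}$. Then
$$p'=-bp,\qquad b'=\tfrac12-p^2.\tag{2}$$
The equation for $q$ is Lipschitz at the equilibrium $q=1$, and $0<b'<\frac12$. Hence the solution exists on all of $\mathbb R$.

As $s\to-\infty$ we have $p^2\to\frac12$ and $b\to0$, and all derivatives are bounded by (2). As $s\to+\infty$, $p$ decays at least exponentially, so $b-s/2$ converges. Translate $s$ so that the limit is zero, and put $U(s)=\int_s^\infty p$. Then $p$, $U$ and $b-s/2$ are rapidly decreasing.

We will need the strict inequality
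$$\sup 2bp<\tfrac12.\tag{3}$$
To prove it, note that $4b^2p^2=q(q-1-\log q)$ vanishes at $q=0$ and $q=1$. At its maximum $\log q=2q-2$, so the maximum value is $q(1-q)$. This is less than $\frac14$, because $q=\frac12$ does not satisfy that equation.

Let $A$ be a constant admissible matrix with eigenvalues $a_i$ and trace $\tau$. On $\mathbb R\times\mathbb R^m$ set
$$\gamma=ds^2+\varepsilon^{-2}\sum_ie^{2a_iU}dz_i^2,\qquad \beta=b+\tau p .$$
Use the orthonormal frame $E_0=\partial_s$, $E_i=\varepsilon e^{-a_iU}\partial_{z_i}$. The slices have principal curvatures $\kappa_i=-a_ip$. The curvature operator is diagonal, with
$$K_{0i}=-a_ibp-\kappa_i^2,\qquad K_{ij}=-\kappa_i\kappa_j.\tag{4}$$
Thus $\operatorname{Ric}_{00}=\beta'-\frac12$ and $\operatorname{Ric}_{ii}=\beta\kappa_i$, which is exactly $\mathcal E=0$. Also $\inf\beta>0$, and
$$R=-2\tau bp-(1+\tau^2)p^2\longrightarrow-\tfrac12(1+\tau^2)\quad\text{as }s\to-\infty.\tag{5}$$

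### Codimension two

We use the product of flat space with the known soliton emerging from the punctured plane (see [T2, §3]). Let $w(s)\in(0,1)$ solve
$$w'=\tfrac12\psi(1-w),\qquad \psi=2\sqrt{-w-\log(1-w)} .$$
Then $\psi'=w$, and $\kappa=w/\psi$ is a smooth positive function of $w\in[0,1)$. The solution exists on $\mathbb R$. As $s\to-\infty$, $\psi$ decays exponentially and all derivatives of $\kappa$ are bounded. Since $1-w=e^{-w-\psi^2/4}$, we can translate $s$ so that $\psi-s$ is rapidly decreasing.

Set
$$\gamma=ds^2+\psi^2d\theta^2+\varepsilon^{-2}|dz|^2,\qquad\beta=\psi/2,$$
with frame $E_0=\partial_s$, $E_1=\psi^{-1}\partial_\theta$ and $E_i=\varepsilon\partial_{z_i}$ for $i\ge2$. The only curvature is $K_{01}=-\frac12(1-w)$, and again $\mathcal E=0$.

### Linearization

Let $H$ be a symmetric tensor on either model whose frame components are independent of $z$ and $\varepsilon$. Put $Z_H=\operatorname{div}H-\frac12\nabla\operatorname{tr}H$. The linearization of $\mathcal E$ in the direction $\varepsilon^j(H,Z_H)$ is $\varepsilon^jP_jH$, where
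$$P_jH=\tfrac j2H-\beta\,\partial_sH-\Delta H-2\mathring RH.\tag{6}$$
Here $\partial_s$ acts on components, and $\mathring R$ is the usual action of curvature, with $\mathring R\gamma=\operatorname{Ric}$.

Indeed, the linearization of $2\operatorname{Ric}$ is $-\Delta_LH+\mathcal L_{Z_H}\gamma$, where $\Delta_LH=\Delta H+2\mathring RH-\operatorname{Ric}H-H\operatorname{Ric}$. Since $\mathcal E=0$, the derivation $\frac12\varepsilon\partial_\varepsilon-\mathcal L_X$ multiplies the dual form $E^a$ by $-\frac12-\operatorname{Ric}_{aa}$. These terms cancel the Ricci terms in $\Delta_L$ and the variation of the term $\gamma$ in $\mathcal E$, leaving (6).

## 3. The linear problem

Cover $S$ by finitely many precompact charts with coordinates $z$ and orthonormal frames $e_i$. In codimension two, let $\theta$ be the fibre angle on $Y$. Consider smooth functions of $(\varepsilon,s,y)$ on
$$\{0\le\varepsilon\le\sqrt T,\ \ s\in\mathbb R,\ \ \varepsilon s\le3r_0\}\times Y .$$
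Let $\mathcal P$ be the class of functions $u$ with the following properties, where derivatives include those in $\varepsilon$ and all bounds are uniform in $(\varepsilon,y)$.

* Every coordinate derivative of $u$, including $u$ itself, is bounded for $s\le0$ and grows at most polynomially as $s\to+\infty$.
* In codimension two, $\partial_\theta u$ and all its derivatives are $O(\psi^l)$ as $s\to-\infty$, for every $l$.

Let $\mathcal S\subset\mathcal P$ consist of the rapidly decreasing functions. Then $\mathcal P$ is an algebra, $\mathcal S$ is an ideal, and both are preserved by coordinate derivatives and by $\psi^{-1}\partial_\theta$. By Taylor's formula, an element of $\mathcal S$ vanishing at $\varepsilon=0$ lies in $\varepsilon\mathcal S$. We apply this notation to tensors through their frame components.

In the next lemma $z$ is a parameter. In codimension one, $P_j$ is formed from the model with matrix $A(y)$.

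**Lemma 1.** *Let $j\ge1$ and let $F\in\mathcal S$ be independent of $\varepsilon$. Then $P_jH=F$ has a unique solution $H\in\mathcal S$ independent of $\varepsilon$.*

*Proof.* We reduce to equations
$$\tfrac j2u-\mathcal Du-Bu=f,\qquad\mathcal D=\partial_s^2+d(s)\partial_s,\qquad 0<d\le C(1+|s|),\tag{7}$$
where $B$ is self-adjoint and bounded above by a scalar function $\bar B$. In each case we find $\phi$ such that
$$\tfrac1{10}\le\phi\le1,\qquad|\phi'|\le C,\qquad\mathcal D\phi+\bar B\phi\le\mu\phi\quad\text{with }\mu<\tfrac12.\tag{8}$$

*Codimension one.* Diagonalize $A$ at the given point. Let $J_i$ be the generator of rotations of the $(0,i)$-plane, acting on tensors. Then
$$\Delta H=H''-\tau pH'+\sum\kappa_i^2J_i^2H,$$
so (7) holds with $d=b$ and $B=2\mathring R+\sum\kappa_i^2J_i^2$. We have
$$2\langle\mathring RH,H\rangle=4\sum_{a<c}K_{ac}(H_{aa}H_{cc}-H_{ac}^2),$$
$$|J_iH|^2=8H_{0i}^2+2(H_{00}-H_{ii})^2+2\sum_{k\ne0,i}(H_{0k}^2+H_{ik}^2).$$
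Substituting (4) and $\sum\kappa_i^2=p^2$ gives
$$\begin{aligned}\langle BH,H\rangle={}&-2\sum_{i<k}(\kappa_i-\kappa_k)^2H_{ik}^2-2\sum_i(\kappa_i^2+p^2)H_{0i}^2-2p^2H_{00}^2-2\Big(\sum_i\kappa_iH_{ii}\Big)^2\\&+4bp\sum_ia_i\big(H_{0i}^2-H_{00}H_{ii}\big).\end{aligned}$$
The first line is nonpositive. Since $\sum a_i^2=1$, the second is at most $2bp|H|^2$. By (3), condition (8) holds with $\bar B=2bp$ and $\phi=1$.

*Codimension two.* Now
$$\Delta H=H''+\kappa H'+\psi^{-2}(\partial_\theta+wJ_1)^2H.$$
The eigenvalues of $J_1$ are $\sqrt{-1}\,\sigma$ with $\sigma\in\{0,\pm1,\pm2\}$. On trace-free tensors of the $(0,1)$-plane, where $|\sigma|=2$, the operator $2\mathring R$ equals $1-w$. It equals $-(1-w)$ on the metric of that plane and vanishes on the remaining components.

Expanding in Fourier modes $e^{\sqrt{-1}k\theta}$ gives scalar equations (7) with $d=\beta+\kappa$ and
$$B=\bar B=c(1-w)-\frac{(k+\sigma w)^2}{\psi^2},$$
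where $c=1$ if $|\sigma|=2$ and $c\le0$ otherwise.

Take $\phi=1-0.9w$. A direct computation gives $\mathcal Dw=w(1-w)$, so (8) is immediate when $c\le0$. When $c=1$,
$$\frac{\mathcal D\phi}{\phi}+B=(1-w)\frac{1-1.8w}{1-0.9w}-\frac{(k\pm2w)^2}{\psi^2}.$$
For $w\ge0.3$ this is at most $0.46$. For $w\le0.3$ we have $|k\pm2w|\ge\frac43w$ and $\psi^2\le 2w^2/(1-w)\le\frac{20}7w^2$, so it is at most $1-\frac{28}{45}<0.46$. Thus (8) holds uniformly in $k$.

*Solving (7).* For small $\eta>0$, the function $\phi\,(1+s^2)^\eta$ is a positive strict supersolution of $\frac j2-\mathcal D-\bar B$ that tends to infinity at both ends. Hence the comparison principle holds for bounded functions on every interval. For a solution $u$ of (7), $|u|$ is a subsolution with right side $|f|$. Solving Dirichlet problems on expanding intervals gives a unique bounded solution, with $\sup|u|\le C\sup|f|$.

For each $l$ and all sufficiently large $s$,
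$$(\tfrac j2-\mathcal D-\bar B)s^{-l}\ge\tfrac14s^{-l}.$$
Comparison gives $u=O(s^{-l})$ at $+\infty$.

In codimension two with $k\ne0$, we have $B\le1-1/(4\psi^2)$ near $-\infty$, whereas $\mathcal D\psi^l=O(\psi^l)$. Comparison gives $u=O(\psi^l)$ there. In all other cases the coefficients of (7) have bounded derivatives near $-\infty$.

The equation and interpolation on unit intervals now give the required bounds on $s$-derivatives. The comparison estimates are uniform in $k$, and the derivative estimates lose only powers of $k$. The Fourier coefficients of $F$ decay faster than any power of $k$ in each defining seminorm, so the series converges in $\mathcal S$.

Finally, $d$ is independent of $z$. In codimension one, $B$ is invariantly a polynomial in $A$, $p$ and $bp$. Difference quotients and the same estimates therefore give all $z$-derivatives. ∎

By uniqueness, the solutions in different charts agree as tensors.

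## 4. Approximate solutions

Let $\hat g(t)$ be the Ricci flow on the closed manifold $N$ with $\hat g(0)=g_0$. Fix an increasing diffeomorphism $\xi:\mathbb R\to(0,\infty)$ with $\xi=s$ for $s\ge1$ and $\xi=e^s$ near $-\infty$. In the tube use the time-dependent coordinate $s$ defined by
$$r=\varepsilon\,\xi(s).$$
A pair $(\gamma,X)$ in these coordinates determines a pair $(\bar g,V)$ on the tube by
$$\bar g=t\gamma,\qquad X=tV+\frac{\xi}{2\xi'}\partial_s.\tag{9}$$
The chain rule gives
$$\partial_t\bar g+2\operatorname{Ric}(\bar g)-\mathcal L_V\bar g=\mathcal E(\gamma,X).\tag{10}$$

Let $\chi=\chi(\varepsilon s)$ be a nonincreasing cutoff, equal to $1$ for $\varepsilon s\le r_0$ and to $0$ for $\varepsilon s\ge2r_0$. Put
$$U_\varepsilon=\chi U,\qquad\psi_\varepsilon=\chi\psi+(1-\chi)s,\qquad\beta_\varepsilon=\chi\beta+(1-\chi)s/2 .$$
Define local frames by $E_0=\partial_s$ and:

* in codimension one, $E_i=\varepsilon e^{-U_\varepsilon A}e_i$;
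* in codimension two, $E_1=\psi_\varepsilon^{-1}\partial_\theta$ and $E_i=\varepsilon e_i$ for $i\ge2$, with $e_i$ lifted horizontally by the normal connection.

We call the fields built from the $e_i$ *tangential*. The frames have the following property.

**(F)** *The $E_a$ preserve $\mathcal P$ and $\mathcal S$, and the tangential ones gain a factor $\varepsilon$. The frame components of $[E_a,E_c]$ and of $\varepsilon\partial_\varepsilon E_a$ lie in $\mathcal P$. At $\varepsilon=0$ they equal those of the model.*

Only brackets of two tangential fields need comment. In codimension two they have the form
$$\varepsilon\sum_l c_{ik}^l(z)E_l+\varepsilon^2\psi_\varepsilon\,\Omega_{ik}(z)E_1,$$
with smooth $c$ and $\Omega$.

In codimension one, their components are $\varepsilon$ times sums of products with one factor $e^{U_\varepsilon A}$ and two factors $e^{-U_\varepsilon A}$, one of which may be differentiated in $z$. By Duhamel's formula, each derivative of such a product is bounded for $s\le0$ by
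$$C(1+U)^{l}e^{(\lambda_{\max}-2\lambda_{\min})U}$$
for some $l$. This is bounded because $A$ is admissible, which proves (F).

Let $\hat g_{ac}(r,y,t)$ be the components of $\hat g$ in the frame $(\partial_r,e_i)$, respectively $(\partial_r,r^{-1}\partial_\theta,e_i)$. They are smooth up to $r=0$ and equal $\delta_{ac}$ at $r=t=0$. Fix a cutoff $\zeta(s)\in[0,1]$ equal to $0$ for $s\le1$ and to $1$ for $s\ge2$.

**Lemma 2.** *For every $j\ge1$ there is a pair $(\gamma,X)$ with $\mathcal E(\gamma,X)\in\varepsilon^j\mathcal S$ and*
$$\gamma(E_a,E_c)\in\delta_{ac}+\zeta\big(\hat g_{ac}(\varepsilon s,y,\varepsilon^2)-\delta_{ac}\big)+\varepsilon\chi\mathcal S,\qquad X\in\beta_\varepsilon\partial_s+\varepsilon\chi\mathcal S.\tag{11}$$

*Proof.* For small $T$, the matrix in (11) is uniformly positive definite. By the Koszul formula, the components of $\mathcal E$ are universal polynomials in the components of $\gamma$, $\gamma^{-1}$ and $X$, the coefficients in (F), their frame derivatives, and $\varepsilon\partial_\varepsilon\gamma_{ac}$. So $\mathcal E\in\mathcal P$.

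For $s\ge2$, all these data differ by rapidly decreasing terms from those of the exact solution $(t^{-1}\hat g,\frac s2\partial_s)$, written in the frame with $U=0$ and $\psi=s$. Hence $\mathcal E\in\mathcal S$. At $\varepsilon=0$, by (F), the formula reduces to that of the model and gives zero. This proves the case $j=1$.

Suppose $\mathcal E\in\varepsilon^j\mathcal S$. Write $\mathcal E\in\varepsilon^jF+\varepsilon^{j+1}\mathcal S$ with $F$ independent of $\varepsilon$. Solve $P_jH=-F$ by Lemma 1, and add $\varepsilon^j\chi\,(H,Z_H)$ to the frame components of $(\gamma,X)$, with $Z_H$ computed in the model.

Terms of higher than first order in this correction lie in $\varepsilon^{2j}\mathcal S$. Modulo $\varepsilon^{j+1}\mathcal S$, we may drop tangential derivatives in the linear terms and evaluate their coefficients at $\varepsilon=0$. By (F) and (6), the change in $\mathcal E$ is therefore $\varepsilon^jP_jH$ modulo $\varepsilon^{j+1}\mathcal S$. This completes the induction. ∎

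The associated pair $(\bar g,V)$ equals $(\hat g,0)$ for $r\ge2r_0$, and we extend it so to all of $M$. It has three further properties.

**(a)** The metric $\bar g(t)$ is complete for $t>0$, since $|ds|_\gamma$ is bounded and $s\to-\infty$ at $S$.

**(b)** On a compact subset of the tube, $s\ge c/\varepsilon$ for small $t$. Hence $\bar g-\hat g$, $V$ and the error (10) extend smoothly to $t=0$ and vanish there to infinite order.

**(c)** Uniformly in the tube, in frame components,
$$\nabla^k\mathrm{Rm}(\gamma)=\nabla^k\mathrm{Rm}(\text{model})+O(\varepsilon)\qquad(k\ge0).\tag{12}$$
Indeed, as in the proof of Lemma 2, the difference of the two curvature terms, minus $\zeta\nabla^k\mathrm{Rm}(t^{-1}\hat g)=O(\varepsilon^2)$, lies in $\mathcal S$ and vanishes at $\varepsilon=0$.

In particular, after decreasing $T$ depending on $j$,
$$|\mathrm{Rm}(\bar g)|\le C_*/t,\qquad\text{with }C_*\text{ independent of }j.\tag{13}$$

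## 5. Proof of Theorem A

Removing the vector field requires care. Its flow must map $M$ *onto* $M$, or completeness would be lost.

**Lemma 3.** *Let $V$ be a smooth vector field on $M\times[0,T]$. Suppose the field $X$ defined by (9) satisfies $|X-\beta\partial_s|_\gamma\le C\varepsilon$ in the tube. Then $-V$ generates diffeomorphisms $\Phi_t$ of $M$, smooth on $M\times[0,T]$, with $\Phi_0=\mathrm{id}$. If $y\in Y_1$, $t\to0$ and $r^2/t\to0$, then the $(s,Y)$-coordinates of $\Phi_t(r,y)$ tend to $(-\infty,y)$.*

*Proof.* Along a trajectory in the tube,
$$t\dot s=-\beta+O(\sqrt t),\qquad|\dot r|\le Ct^{-1/2}.\tag{14}$$
The second estimate follows from the first, because $\beta$ is bounded for $s\le1$ and $\beta-s/2$ is bounded for $s\geq1$. The first shows that no trajectory reaches $s=-\infty$ at a positive time, in either time direction.

It remains to exclude a trajectory that leaves every compact set as $t\downarrow0$. By (14), such a trajectory has $r\to0$. In the variable $\lambda=-\log t$,
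$$\frac{ds}{d\lambda}\ge\beta-Ce^{-\lambda/2}.$$
Since $\beta>0$, the coordinate $s$ is bounded below as $\lambda\to\infty$. Then $\beta$ has a positive lower bound along the trajectory, so $s\to+\infty$. Eventually $ds/d\lambda\ge s/2-C$, and $(s-2C)e^{-\lambda/2}$ is positive and nondecreasing. This contradicts $r=se^{-\lambda/2}\to0$. So every trajectory exists on all of $[0,T]$, proving the first assertion.

Now start at $(r,y)$ with $y\in Y_1$. The tangential frame fields have length at most $\varepsilon$ in $Y_1$, so $|\dot y|\le C$. By (14), $s\le C$ at time $r^2$. Since $\inf\beta>0$, at a small later time $t$ we have $s\le C-c\log(t/r^2)$. ∎

**Lemma 4.** *There is a dimensional constant $c_n$ with the following property. Let $\tilde g$ be smooth on $M\times[0,T]$ and complete for $t>0$. Suppose $G=\partial_t\tilde g+2\operatorname{Ric}(\tilde g)$ vanishes to infinite order at $t=0$, and*
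$$|\mathrm{Rm}|\le C_*/t,\qquad|\nabla^k\mathrm{Rm}|\le C_kt^{-1-k/2},\qquad|\nabla^kG|\le C_kt^{\alpha-1-k/2}$$
*for all $k\geq0$, where $\alpha\ge c_nC_*+3$. After decreasing $T$, there is a tensor $h$, smooth on $M\times[0,T]$, with $|\nabla^kh|\le C_k't^{\alpha-k/2}$, such that $g=\tilde g+h$ solves*
$$\partial_tg=-2\operatorname{Ric}(g)+\mathcal L_Wg,\qquad W^k=g^{il}\big(\Gamma_{il}^k(g)-\Gamma_{il}^k(\tilde g)\big).$$

*Proof.* The equation is
$$(\partial_t-\Delta_L)h=-G+Q(h),\qquad Q(h)=h*\nabla^2h+\nabla h*\nabla h+\mathrm{Rm}*h*h,\tag{15}$$
where the contractions have coefficients depending smoothly on small $h$.

Near $(x,t_0)$, rescale parabolically by $t_0^{-1}$ and pull back by the exponential map at $(x,t_0)$. On a ball of fixed radius and for rescaled times in $[\frac12,1]$, the metric is uniformly equivalent to the Euclidean one. All spatial derivatives of the metric and of its time derivative are uniformly bounded there. No injectivity radius bound is needed.

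Fix $\nu\in(0,1)$. Let $\|h\|$ be the supremum over these charts of $t_0^{-\alpha}$ times the $C^{2+\nu,1+\nu/2}$ norm, with $h$ rescaled like the metric. Define $\|F\|'$ in the same way, using $t_0^{1-\alpha}$ and $C^{\nu,\nu/2}$.

For a suitable $c_n$ and small $T$, a solution of $(\partial_t-\Delta_L)h=F$ satisfies
$$(\partial_t-\Delta)|h|\le\frac\Lambda t|h|+|F|,\qquad\Lambda=c_nC_*+1<\alpha .$$
Solve with zero initial and boundary data on $\Omega\times[\delta,T]$, where $\Omega\Subset M$. Comparison gives $|h|\le C\|F\|'t^\alpha$. Let $\Omega$ exhaust $M$ and $\delta\to0$. Interior Schauder estimates yield a solution with $\|h\|\le C\|F\|'$, where $C$ is independent of small $T$.

This solution is unique among those of finite norm. Indeed, the maximum principle on $[\delta,T]$ bounds the difference of two by $C(t/\delta)^\Lambda\delta^\alpha$, which tends to zero with $\delta$.

On a fixed ball of this Banach space,
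$$\|Q(h_1)-Q(h_2)\|'\le CT^\alpha\|h_1-h_2\|.$$
For small $T$, Picard iteration starting from zero therefore solves (15). Interior estimates give the higher derivative bounds.

Finally, on a precompact open set extend $\tilde g$ smoothly to $t<0$, and extend $h$ and $G$ by zero. Then $G$ is smooth and, since $\alpha\ge3$, $h$ is a $C^{2+\nu,1+\nu/2}$ solution of (15) across $t=0$. By interior regularity it is smooth. ∎

**Proof of Theorem A.** Choose $j$ with $\alpha=j/2\ge c_nC_*+3$. This is possible because $C_*$ in (13) is independent of $j$. Let $(\bar g,V)$ be given by Lemma 2.

Pull $\bar g$ back by the diffeomorphisms of Lemma 3. By (10) and (a)–(c), the result satisfies the hypotheses of Lemma 4. Apply that lemma and push the solution forward again. We obtain metrics $g^\sharp=\bar g+h$, complete for $t>0$, with
$$\partial_tg^\sharp=-2\operatorname{Ric}(g^\sharp)+\mathcal L_{V+W}g^\sharp,\qquad|\nabla^kh|\le C_kt^{\alpha-k/2},\qquad|tW|_\gamma\le Ct^\alpha .$$

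Lemma 3 also applies to $V+W$. If $\Phi_t$ is the resulting family, then $g(t)=\Phi_t^*g^\sharp(t)$ is an instantaneously complete Ricci flow with $g(0)=g_0$ and $|\mathrm{Rm}|\le C/t$. Estimate (12) holds for $t^{-1}g^\sharp$ as well. Together with (5) and the last assertion of Lemma 3, it gives (1). ∎

**Proof of the Corollary.** Extend the metric smoothly to the double of the manifold, let $S$ be the boundary, and restrict the flows of Theorem A to the original interior.

Since $m\ge2$, a small chart on the inward side of $Y_1$ carries a smooth trace-free symmetric field $A_0$ of unit norm. For any small smooth $\vartheta\ge0$ supported in this chart,
$$A=\cos\vartheta\;I/\sqrt m+\sin\vartheta\;A_0$$
is admissible and has trace $\sqrt m\cos\vartheta$. By (1), the flow on any interval $[0,\delta]$ determines the function $\vartheta$. ∎

## 6. Proof of Theorem B

We use the area inequality for minimal spheres under Ricci flow, which goes back to Hamilton [H]; see also [CM]. A minimizing sphere need not exist here, because the end may be collapsed. We replace it by almost minimizers with small mean curvature.

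We use two published results.

* **Pseudolocality** ([P, §10.3], [Lu]). There is $\eta_0>0$ with the following property. Suppose a complete three-dimensional Ricci flow of bounded curvature initially has $|\mathrm{Rm}|\le\rho^{-2}$ on $B(x,\rho)$, and this ball has at least $1-\eta_0$ times the Euclidean volume. Then $|\mathrm{Rm}|(x,t)\le(\eta_0\rho)^{-2}$ for $t\le(\eta_0\rho)^2$, as long as the flow is defined.
* **Meeks–Yau** ([MY, Theorem 7]). In a compact three-manifold with strictly convex boundary, $\pi_2$ is generated as a $\pi_1$-module by finitely many minimally immersed spheres. Each has least area among maps outside the submodule generated by its predecessors.

Suppose the flow in Theorem B exists. Let $r$ now denote the $g_0$-distance to the isolated point, and let $D=\{0<r\le r_1\}$ with $r_1$ small. Decrease $T$ so that $\partial D$ is strictly convex for every $g(t)$. Call a smooth map $S^2\to D$ *essential* if it is not null-homotopic in $D$. Let $a(t)\ge0$ be the infimum of the $g(t)$-areas of essential maps. The curvature bound makes $a$ continuous on $(0,T]$.

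**Step 1: $a(t)\le Ct$ for small $t$.** If $r(x)$ is small, the hypotheses of pseudolocality hold for $g(\delta)$ with $\rho=r(x)/2$, for all sufficiently small $\delta$. Letting $\delta\to0$, we find $|\mathrm{Rm}|\le1/t$ on the sphere $\{r=2\sqrt t/\eta_0\}$ throughout $[0,t]$. Its $g(t)$-area is therefore at most $Ct$.

**Step 2: almost minimizers.** Fix $t>0$ and write $g=g(t)$. We claim that for every $\eta>0$ there is an essential immersed sphere $\Sigma$, with mean curvature $\mathsf H$, such that
$$|\Sigma|_g\le a+\eta,\qquad\int_\Sigma\mathsf H^2\le C\eta.\tag{16}$$

Choose an essential $\Sigma_0$ of area at most $a+\eta$. By completeness there is a smooth proper function $\varrho\ge0$ on $D$ with $|\nabla\varrho|\le1$.

Fix a smooth $F:\mathbb R\to\mathbb R$ with bounded second derivative such that $F=1$ on $(-\infty,0]$, $F'<0$ on $(0,\infty)$ and $F(1)=0$. Since $1-F\ge0$, we have $F'^2\le C(1-F)$. Thus $F'^2\le C(1-F^2)$ wherever $F\ge0$.

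Put $f=F(\varrho-l)$. Choose $l$ so that $l+1$ is a regular value of $\varrho$, and so large that $f=1$ near a compact connected set containing $\partial D$ and $\Sigma_0$. Let $D'$ be the component of $\{f\ge\delta\}$ containing that set.

In the metric $f^{-2}g$, the principal curvatures of $\{f=\delta\}$ are $|\nabla f|+O(\delta)$. So for small $\delta>0$, $D'$ is compact with strictly convex boundary. Let $\Sigma$ be the first Meeks–Yau sphere of $(D',f^{-2}g)$ that is essential in $D$. Its predecessors generate a submodule that maps to zero in $\pi_2(D)$, so $\Sigma_0$ is a competitor for $\Sigma$. Hence
$$a\le|\Sigma|_g\le\int_\Sigma f^{-2}\,dA_g\le a+\eta .$$
Minimality in $f^{-2}g$ gives $\mathsf H^2\le4|\nabla f|^2/f^2\le C(f^{-2}-1)$. Integrating proves (16).

**Step 3: the contradiction.** The maximum principle gives $R\ge-3/(2t)$. In dimension three, $\operatorname{tr}_\Sigma\operatorname{Ric}=\frac12R+\sec(T\Sigma)$, and the Gauss equation gives $\sec(T\Sigma)\ge K_\Sigma-\mathsf H^2/4$. By Gauss–Bonnet, at the fixed time $t$,
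$$\frac d{dt}|\Sigma|_{g(t)}=-\int_\Sigma\operatorname{tr}_\Sigma\operatorname{Ric}\le\frac3{4t}(a+\eta)-4\pi+C\eta .$$
Shi's estimates [Sh] bound the second time derivative of $|\Sigma|$ near $t$, uniformly for $\eta\le1$. Letting $\eta\to0$ in Taylor's formula shows that the upper right Dini derivative of $a$ is at most $\frac3{4t}a-4\pi$.

Thus $t^{-3/4}a(t)+16\pi t^{1/4}$ is nonincreasing. It is positive, yet by Step 1 it tends to zero as $t\downarrow0$. This is impossible. ∎

## 7. Proof of Theorem C

Extend $g_0$ to an $O(n)$-invariant metric on $S^n$. Each step of the construction with $A=I/\sqrt m$ preserves this symmetry. So on the open ball $g(t)=d\rho^2+\varphi^2g_{S^m}$, where $\rho$ is the distance from the centre at time $t$. Put
$$v=\varphi_\rho,\qquad K=-\varphi_{\rho\rho}/\varphi,\qquad L=(1-v^2)/\varphi^2 .$$
Then $L_\rho=2(v/\varphi)(K-L)$. In unnormalized form, the evolution equations of [L2, §2] read
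$$(\partial_t-\Delta)L=2mL^2+4\varphi^{-2}(K-L)+2(K-L)^2,\tag{17}$$
$$(\partial_t-\Delta)(K-L)=(4mL-2n\varphi^{-2})(K-L).\tag{18}$$

Let $\widetilde\Delta$ be the Laplacian of the smooth metric $d\rho^2+\varphi^2g_{S^{m+2}}$. Where $v>0$, equation (17) becomes
$$\partial_tL=\widetilde\Delta L+\frac\varphi v(K+L)L_\rho+2mL^2,\tag{19}$$
which is regular at the centre. The maximum principle applies to (19) on any compact interval of positive times on which curvature and $\varphi/v$ are bounded. One can use $\log(1+\rho^2)$ as the exhaustion function.

**Step 1: small times.** We estimate $L$ using the isometric metrics $g^\sharp(t)$. By (4) and (12), for every fixed $s_0\geq2$ there is $c>0$ such that
$$L\le-c/t\quad\text{on }\{s\le s_0\}\text{ for small }t.\tag{20}$$

For $s\ge2$, write $\hat g=\hat a^2dr^2+\hat\varphi^2g_{S^m}$. By (11) and the bounds on $h$,
$$g^\sharp=\hat a^2(1+\varepsilon u_1)^2dr^2+\hat\varphi^2e^{2U_\varepsilon/\sqrt m}(1+\varepsilon u_2)^2g_{S^m},\qquad|u_i|+|\partial_su_i|\le C/s .$$
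The function $U_\varepsilon$ is nonnegative and is nondecreasing in the outward direction $-\partial_r$. So for $s\ge s_0$,
$$v/\varphi\ge\hat v/\hat\varphi-C/s_0,\qquad\varphi^{-2}\le\hat\varphi^{-2}+C/s_0 .$$
Since $\hat v/\hat\varphi$ has a positive lower bound in the tube, this gives $L\le\hat L+C/s_0$ when $s_0$ is large. Outside the tube $L=\hat L+o(1)$. The hypothesis $\varphi'\ge1$ gives $\hat L\le Ct$ on the ball. Combining these estimates with (20) and letting $s_0\to\infty$,
$$\limsup_{t\to0}\ \sup L(\cdot,t)\le0.\tag{21}$$

The function $\varphi$ is uniformly bounded outside $\{s\le2\}$. By (20) and (21), $v^2/\varphi^2=\varphi^{-2}-L$ therefore has a positive lower bound for $0<t\le T$, if $T$ is small. Since $v=1$ at the centre, $v>0$ and $\varphi/v$ is bounded.

Apply the maximum principle to (19) from time $\delta$, and let $\delta\to0$. This gives $L\le0$. By (20) and the strong maximum principle, $L<0$. The complement of $\{s\le2\}$ in the ball is precompact, so $\sup L(\cdot,T)<0$. Choose $T_1>0$ with
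$$L(\cdot,T)\le-\frac1{2m(T+T_1)}.$$

**Step 2: large times.** Continue the flow as the maximal complete solution of bounded curvature [Sh]. It stays rotationally symmetric by uniqueness [CZ].

As long as $\sup L<0$, we have $\varphi/v\le|L|^{-1/2}$. Comparison in (19) with the homothetic hyperbolic solutions then gives
$$-\frac1{2mt}\le L\le-\frac1{2m(t+T_1)}\qquad(t\ge T).\tag{22}$$
For the lower bound, start the comparison at time $\delta$ and let $\delta\to0$. By continuity of $\sup L$, (22) holds for as long as the flow exists.

From (18) and (22),
$$(\partial_t-\Delta)(K-L)^2\le-\frac4{t+T_1}(K-L)^2 ,$$
so $|K-L|\le C(t+T_1)^{-2}$. The curvature cannot blow up, and the flow exists for all time. Every sectional curvature equals $-1/(2mt)+O(t^{-2})$, uniformly in space.

Finally,
$$t\,\partial_t(g/t)=-2\big(\operatorname{Ric}+g/(2t)\big).$$
Measured in $g/t$, the right side is $O(t^{-1})$. By Shi's estimates and interpolation, each of its covariant derivatives is $O(t^{-1/2})$. These bounds are integrable against $dt/t$. So $g(t)/(2mt)$ converges smoothly, with uniform $C^0$ error $O(1/t)$, to a metric of curvature $-1$. The limit is uniformly equivalent to $g(T)$ and is therefore complete. ∎

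For related convergence results starting from complete, rotationally symmetric, asymptotically hyperbolic metrics, see Bahuaud and Woolgar [BW].

## References

[BW] E. Bahuaud, E. Woolgar, *Asymptotically hyperbolic normalized Ricci flow and rotational symmetry*, Comm. Anal. Geom. 26 (2018).

[CM] T. Colding, W. Minicozzi, *Estimates for the extinction time for the Ricci flow on certain 3-manifolds and a question of Perelman*, J. Amer. Math. Soc. 18 (2005).

[CZ] B.-L. Chen, X.-P. Zhu, *Uniqueness of the Ricci flow on complete noncompact manifolds*, J. Differential Geom. 74 (2006).

[GLS] H. Ge, A. Lin, L. Shen, *The Kähler–Ricci flow on pseudoconvex domains*, Math. Res. Lett. 26 (2019).

[GT] G. Giesen, P. Topping, *Existence of Ricci flows of incomplete surfaces*, Comm. Partial Differential Equations 36 (2011).

[H] R. Hamilton, *The formation of singularities in the Ricci flow*, Surveys in Differential Geometry II (1995).

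[HLT] S. Huang, M.-C. Lee, L.-F. Tam, *Instantaneously complete Chern–Ricci flow and Kähler–Einstein metrics*, Calc. Var. Partial Differential Equations 58 (2019).

[HP1] S. Huang, Z. Peng, *Strong uniqueness for instantaneously complete Chern–Ricci flow*, arXiv:2610.08233.

[HP2] S. Huang, Z. Peng, *Pseudolocality and strong uniqueness for complete Ricci flows*, arXiv:2610.18364.

[Le] M.-C. Lee, *Uniqueness of Ricci flow with scaling invariant estimates*, arXiv:2503.20292.

[L1] G. Li, *A Loewner–Nirenberg phenomenon for Ricci flow on compact manifolds with boundary*, arXiv:2604.20375.

[L2] G. Li, *A Loewner–Nirenberg phenomenon for Ricci flow on compact manifolds with boundary. II*, arXiv:2604.20383.

[Lu] P. Lu, *A local curvature bound in Ricci flow*, Geom. Topol. 14 (2010).

[MY] W. Meeks, S.-T. Yau, *Topology of three dimensional manifolds and the embedding problems in minimal surface theory*, Ann. of Math. 112 (1980).

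[P] G. Perelman, *The entropy formula for the Ricci flow and its geometric applications*, arXiv:math/0211159.

[Sc] M. Schulz, *Incomplete Yamabe flows and removable singularities*, arXiv:1907.02059.

[Sh] W.-X. Shi, *Deforming the metric on complete Riemannian manifolds*, J. Differential Geom. 30 (1989).

[T1] P. Topping, *Uniqueness of instantaneously complete Ricci flows*, Geom. Topol. 19 (2015).

[T2] P. Topping, *Ricci flows with unbounded curvature*, Proc. ICM Seoul 2014, arXiv:1408.6866.
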